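# Isentropes of Real Polynomial Maps Are Cellular, but Need Not Be Contractible

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Folding points and folding values
3. Periodic patterns and boxes
4. The pull-back iteration
5. Contractibility of entropy windows
6. Cellularity of isentropes
7. Cubic isentropes which are not path connected

Appendix: Polynomials of degree exactly $d$

References

## §1. Introduction

Let $f$ be a real polynomial which carries the interval $I=[-1,1]$ into itself. The number of monotone pieces of the iterate $f^{\circ n}$ grows at an exponential rate $h(f)$, the topological entropy. As long as the degree stays bounded, $h$ is a continuous function of the coefficients [MT, 4.2]. In the quadratic family it is a monotone function of the single parameter. With several parameters, the usual substitute for monotonicity is the statement that the level sets of $h$, or *isentropes*, are connected.

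Milnor and Tresser [MT] proved this for the two families of cubic maps, and showed that cubic isentropes are cellular. (A compact subset of $\mathbb R^n$ is *cellular* if it is an intersection of closed $n$-cells, each lying in the interior of the one before.) Radulescu [Ra] treated compositions of two quadratic maps. Bruin and van Strien [BS1] proved connectedness in every degree for polynomials whose critical points all lie in $I$. Kozlovski [K] gave a shorter proof, which also covers compositions of such polynomials. Both of these proofs depend on the rigidity theorem of [KSS]. Three questions remained.

1. Are isentropes connected when the critical points are unrestricted? This is Tresser's conjecture, stated in [BS1], where partial progress by Cheraghi and van Strien in degree four is reported.
2. Are isentropes cellular in higher degrees [MT, §1]?
3. Are isentropes contractible? This was asked in [MT], conjectured in [BS1], and listed as open in [K].

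We will show that the answers are yes, yes and no.

Fix $d\ge3$ and fix the boundary values $f(-1),f(1)\in\{\pm1\}$. We consider the following families.

- $\mathcal P$ consists of all real polynomials of degree at most $d$ which map $I$ into itself with these boundary values.
- $\mathcal P^+$ and $\mathcal P^-$ are the halves of $\mathcal P$ on which the coefficient of $x^d$ is $\ge0$, respectively $\le 0$.
- $\mathcal R$, defined when $f(1)=(-1)^df(-1)$, consists of the $f\in\mathcal P$ with $f'=\kappa\prod_{i=1}^{d-1}(x-c_i)$, where $c_i\in I$ and $\kappa f(1)\ge0$. This is the family of [MT].

The first three are compact convex bodies in $\mathbb R^{d-1}$. The last becomes one when it is parametrized by critical values [MT, 3.3]. By a *window* in a family $\mathcal F$ we mean a set $h^{-1}(J)$, where $J$ is a non-empty relatively open subinterval of $h(\mathcal F)$.

**Theorem A.** *In each of these families, every window is contractible and every isentrope is cellular, hence connected. Isentropes are also connected within the set of maps in $\mathcal P^+$, or in $\mathcal P^-$, whose degree is exactly $d$.*

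**Theorem B.** *In each of the two cubic families $\mathcal R$, infinitely many isentropes are not path connected. In particular they are neither contractible nor locally connected.*

A cubic map of positive entropy has two distinct critical points inside $I$, so Theorem B disproves the conjecture in the form given in [BS1]. Isentropes which are not locally connected were previously known only in higher degrees [BS2]. Our counterexamples are cubic, and we do not decide contractibility separately for each $d\ge4$. Theorem A also makes no claim about isentropes in the non-compact family of [BS1], where the critical points must be distinct.

The proof of Theorem A uses neither the rigidity theorem nor density of hyperbolicity. Its analytic ingredient is the contraction underlying Thurston's pull-back map [DH]. Here we mark only a few periodic orbits, and let the Teichmüller map of each step carry the critical values along. Partial markings occur in Epstein's deformation spaces [E]. The real pull-back map, and the use of critical points to keep marked points apart, are found in [MvS, II.4] and recently in [vS]. Related contraction arguments give transversality [LSvS] and exclude bone-loops [G]. Our convex models come from the stunted sawtooth maps of [MT].

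The proof of Theorem B follows two critical orbits through a saddle-node gate. This is the mechanism of [FT] and [BS2], and is a real case of parabolic implosion [D]. As in [K], we locate the isentrope by means of maps of constant slope.

After some preparation in §2, we show in §3 that finitely many periodic orbits suffice to detect lower bounds for entropy on a compact set of maps. In §4 we prove that the maps having prescribed periodic orbits form a contractible set. These sets are assembled in §5, and cellularity follows in §6. Theorem B is proved in §7, which is independent of §§3–6. The last assertion of Theorem A is proved in the Appendix.

## §2. Folding Points and Folding Values

Let $\mathcal F$ be one of our families, and put $\sigma_j=(-1)^{j+1}f(-1)$. The successive monotone pieces of a non-constant $f\in\mathcal F$ have directions $\sigma_0,\sigma_1,\dots$. Hence its number $k$ of turning points in $(-1,1)$ satisfies $\sigma_k=f(1)$. To the constant map, when there is one, we assign $k=-1$.

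From now on $m\ge-1$ is an integer with $\sigma_m=f(1)$, not exceeding the largest $k$ which occurs in $\mathcal F$. Let $\mathcal F_m\subset\mathcal F$ be the compact set where $k\le m$.

For $m\geq0$, let $\widetilde{\mathcal F}_m$ be the compact space of pairs $(f,\mathbf c)$, with $f\in\mathcal F$ and
$$-1=c_0\le c_1\le\dots\le c_m\le c_{m+1}=1,$$
such that $\sigma_jf$ is non-decreasing on the $j$-th *lap* $[c_j,c_{j+1}]$ for each $j$. A lap may be a single point, and the $c_j$ need not be critical points. The *folding values* $v_j=f(c_j)$ are conveniently described by the coordinates $p_j=(1-\sigma_jv_j)/2$. Then $p_0=p_{m+1}=1$, and $\mathbf p=(p_1,\dots,p_m)$ lies in the polyhedron
$$P^m=\{\mathbf p\;;\;p_j\le1,\quad p_j+p_{j+1}\ge1\ \text{ for }0\le j\le m\}.$$
The equation $p_j+p_{j+1}=1$ means that $v_j=v_{j+1}$. For $m\ge1$, let $\Lambda^0\subset P^m$ be the union of the faces defined by these equations, and let $\Lambda\subset\widetilde{\mathcal F}_m$ be its preimage. Note that $(f,\mathbf c)\in\Lambda$ if and only if $f\in\mathcal F_{m-2}$.

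**Lemma 2.1.** *The maps $\widetilde{\mathcal F}_m\to\mathcal F_m$ and $\widetilde{\mathcal F}_m\to P^m$ are onto, with contractible fibers.*

**Proof.** If $f$ is constant then $\mathbf c$ is arbitrary. Otherwise $\mathbf c$ consists of the $k$ turning points together with $(m-k)/2$ double points placed anywhere in $I$. In both cases the choices form a simplex. This settles the first map, and also the fiber of the second map over a constant vector $\mathbf v$.

If $\mathbf v$ is not constant, delete repetitions and non-extreme intermediate entries to obtain a strictly alternating sequence $u_0,\dots,u_{k+1}$. The fiber can be identified with the set of $f\in\mathcal F$ with turning values $u_1,\dots,u_k$, since $f$ and $\mathbf v$ determine $\mathbf c$. Write $f'=wq$, where $q$ has degree $k$ and vanishes at the turning points, and where $w\ge0$ on $I$ with $\int_Iw=1$.

The condition $f\in\mathcal F$ restricts $w$ as follows. For $\mathcal P$ we need $\deg w\le d-1-k$. For $\mathcal P^\pm$ there is also a weak sign condition on the coefficient of degree $d-1-k$. These conditions define non-empty convex sets. For $\mathcal R$, the weight $w$ must be a multiple of a product of $(d-1-k)/2$ factors $(x-z)^2$ with $z\in I$, and such weights form a topological simplex.

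It remains to see that each $w$ occurs exactly once. We use the argument of Douady and Sentenac [MT, Appendix A]. Let $q$ range over the connected set of polynomials of degree $k$ with leading coefficient of sign $\sigma_k$ and simple zeros $z_1<\dots<z_k$ in $(-1,1)$. With $z_0=-1$ and $z_{k+1}=1$, consider
$$q\longmapsto\Big(\int_{z_i}^{z_{i+1}}|wq|\Big)_{0\le i\le k}\in(0,\infty)^{k+1}.$$
A polynomial in the kernel of the derivative has a zero inside each of the $k+1$ intervals, and so vanishes. The map is proper: the sum of its components is comparable to the size of the leading coefficient, and a component tends to zero when two of the $z_i$ collide. Hence it is a diffeomorphism, and exactly one $q$ gives the values $|u_{i+1}-u_i|$. Thus $f\mapsto w$ is a homeomorphism from the compact fiber onto the set of weights. ∎

Apart from the sets defined by entropy, all the sets and projections in §§2–5 are semi-algebraic. Hence any finite collection of the compact ones can be triangulated simultaneously [BCR]. We will use two standard facts.

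**Nerve Theorem** [Bj]. *If a finite complex is covered by subcomplexes all of whose non-empty intersections are contractible, then it has the homotopy type of the nerve of the cover.*

**Smale's Theorem** [Sm]. *A proper semi-algebraic surjection between locally compact semi-algebraic sets, with contractible fibers, is a homotopy equivalence over every open subset of its image.*

Thus $\widetilde{\mathcal F}_m$ and $\mathcal F_m$ are contractible, and their corresponding windows are homotopy equivalent. The entropy on $\mathcal F_m$ takes exactly the values in $[0,\log(m+1)]$, the maximum being attained over $\mathbf p=(1,\dots,1)$.

Call a quasiconformal homeomorphism $\phi$ of $\mathbb C$ *real* if it commutes with complex conjugation and fixes $\pm1$. Let $\mu$ be its Beltrami coefficient and let $f\in\mathcal F$ be non-constant. There is a unique real $\phi'$ with coefficient $f^*\mu$, called the *lift* of $\phi$, and $\phi\circ f\circ\phi'^{-1}$ is a real polynomial. This polynomial has the same degree and the same leading sign as $f$, and its critical points correspond to those of $f$ under $\phi'$. Therefore
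$$(\phi\circ f\circ\phi'^{-1},\ \phi'(\mathbf c))\in\widetilde{\mathcal F}_m,$$
with folding values $\phi(v_j)$.

## §3. Periodic Patterns and Boxes

Fix $m\ge1$. A *word* is a periodic sequence $a=(a_0,a_1,\dots)$ of symbols from $\{0,\dots,m\}$, and $\tau$ denotes the shift. Order the words as in kneading theory: if $a$ and $b$ first differ at index $i$, then $a<b$ means that $\sigma_{a_0}\cdots\sigma_{a_{i-1}}(b_i-a_i)>0$. A *cycle* $\alpha$ is the set of all shifts of one word.

**Definition.** A cycle of period $n\ge3$ is *good* if

1. $\sigma_{a_0}\cdots\sigma_{a_{n-1}}=-1$, and
2. when $n$ is even, $a_i\ne a_{i+n/2}$ for more than $m$ values of $i$ with $0\le i<n/2$.

A *pattern* is a finite union of good cycles, any two of whose periods differ by a factor greater than $2$.

The *labels* of a pattern are its words together with two end labels $-1$ and $1$. The end labels come first and last, and $\tau$ acts on them as $f$ does. A *configuration* $y=(y_a)$ is a strictly increasing map from the labels to $I$ with $y_{\pm1}=\pm1$.

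For a good cycle $\alpha$ of period $n$, let $V_\alpha\subset\widetilde{\mathcal F}_m$ be the set of pairs having an orbit $(x_a)_{a\in\alpha}$ of period exactly $n$, with $f(x_a)=x_{\tau a}$ and with $x_a$ in the closed lap numbered $a_0$. The orbit is unique, because the points which follow these laps for $n$ steps form an interval on which $f^{\circ n}$ is non-increasing. The orbits belonging to the cycles of a pattern are disjoint, so together they form a configuration. They satisfy
$$\sigma_jv_j\ \le\ \sigma_jx_{\tau a}\ \le\ \sigma_jv_{j+1},\qquad j=a_0. \tag{1}$$

Let $U_\alpha\subset V_\alpha$ be the set where all these inequalities are strict, or equivalently where the orbit lies in the open laps. This set is open in $\widetilde{\mathcal F}_m$, since $f^{\circ n}(x)-x$ changes sign at $x_a$.

**Lemma 3.1.** *Suppose that $h>t\geq0$ on a compact set $Y\subset\widetilde{\mathcal F}_m$. Then there is a pattern, with periods as large as we like, such that the sets $U_\alpha$ of its cycles cover $Y$ and such that $h>t$ on each $V_\alpha$.*

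**Proof.** It suffices to find, for each $(f,\mathbf c)\in Y$, a fixed neighborhood which lies in $U_\alpha$ for good cycles $\alpha$ of arbitrarily large period, with $h>t$ on $V_\alpha$.

By [MSz] (see also [ALM, §4.3]) there is a *horseshoe*: disjoint closed intervals $A_1<\dots<A_M$ in a closed interval $A$, each mapped over $A$ by $f^{\circ n}$. Here $M$ can be taken large and $n^{-1}\log M$ close to $h(f)$. We improve the horseshoe in two ways, at an arbitrarily small cost in $n^{-1}\log M$.

*First, we arrange that $f^{\circ i}(A_l)$ avoids all the $c_j$ for $0\le i<n$.* For finite strings $u$ of indices, choose the usual nested closed intervals $A_u$, with $f^{\circ n}(A_{lu})=A_u$. Only finitely many points meet some $c_j$ within $n$ steps, and each lies in at most one $A_u$ of a given string length $r$. Forbid these boundedly many strings. There remains a subshift of finite type whose entropy tends to $\log M$ as $r\to\infty$. The long loops at a suitable string $u$ of this subshift give a horseshoe in $A_u$ of the required kind. After discarding its two outermost intervals and renaming, each $A_l$ lies in the interior of $A$ and is mapped monotonically onto $A$.

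*Second, we arrange that both directions of monotonicity occur.* If only one does, pass to the second iterate, so that all branches are increasing. Between two branches, $f^{\circ n}$ descends across $A$. So all but finitely many points of $A$ are covered by the images of finitely many open intervals in this gap, on which $f^{\circ n}$ is decreasing and whose first $n$ images avoid the $c_j$. All but countably many nested sequences of intervals $A_u$ shrink to points, so one of these images contains some $A_u$. Pulling back gives a decreasing branch for a higher iterate, which we adjoin to the increasing ones.

We may assume that $n^{-1}\log(M-2)>t$. After shrinking $A$ slightly, the horseshoe persists, with the same open laps, on a neighborhood of $(f,\mathbf c)$. Its intervals define $M$ distinct blocks of $n$ symbols. Every periodic concatenation of blocks is followed by a periodic point of every pair in the neighborhood.

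For large even $L$, consider the concatenations of $L$ blocks which satisfy condition 1 and begin with a fixed prefix, in which each block is followed somewhere by block $1$ and somewhere by block $M$. There are at least a constant times $M^L$ of these. One which has period less than $nL$, or violates condition 2, is determined by its first half up to $O(L^m)$ choices. Hence some concatenation defines a good cycle $\alpha$ of period $nL$.

For any map in $V_\alpha$, take the convex hull of the orbit points at which block $l$ begins. These $M$ hulls are disjoint and occur in order. By the choice of prefix, the $n$-th iterate maps each of them over all the hulls with $1<l<M$. Hence $h\ge n^{-1}\log(M-2)>t$. ∎

**Lemma 3.2.** *In a non-empty pattern, no two adjacent labels remain adjacent under all iterates of $\tau$.*

**Proof.** Suppose that $a$ and $b$ do. Neither is an end label, since only two words are adjacent to end labels and all periods are at least $3$. Let $n$ be the period of $a$. Every $\tau^{in}b$ is adjacent to $a$, so the period of $b$ divides $2n$. By symmetry the two periods differ by a factor at most $2$. Thus $b=\tau^ia$ for some $i$.

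In the cyclic sequence $a,\tau^ia,\tau^{2i}a,\dots$ each label is adjacent to the next. In a linearly ordered set this forces the sequence to have length two, so $i\equiv n/2$. But the initial symbol is a non-decreasing function of the word, so it changes across at most $m$ adjacent pairs. This contradicts condition 2. ∎

**Definition.** Fix a pattern $\Pi$ and a configuration $y^0$ for it. A *box* $D\subset\widetilde{\mathcal F}_m$ is specified by

- a possibly empty pattern $\pi\subset\Pi$, with the requirement that $D\subset V_\alpha$ for each cycle $\alpha$ of $\pi$,
- a choice of some of the inequalities (1) for $\pi$, which are required to be equalities, and
- a choice of some equations $v_j=v_{j+1}$.

Its *model* $D^0\subset P^m$ is the convex polyhedron defined by the same linear conditions, with $x$ replaced by $y^0$. The models $V^0_\alpha$ and $U^0_\alpha$ are defined in the same way.

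An intersection of boxes is a box, and its model is the intersection of the models. In the model, each inequality (1) takes the form $p_j\ge t$ with $0<t<1$.

Given a point of a box, we can apply to its folding values an increasing homeomorphism of $I$ which takes each $x_a$ to $y^0_a$. This gives a point of the model, satisfying the same equalities and the same strict inequalities. Consequently:
$$D^0=\emptyset\Rightarrow D=\emptyset,\qquad D^0\cap U^0_\alpha=\emptyset\Rightarrow D\cap U_\alpha=\emptyset,\qquad D^0\subset\Lambda^0\Rightarrow D\subset\Lambda. \tag{2}$$

## §4. The Pull-back Iteration

**Theorem 4.1.** *Every box is compact. If its model is non-empty, then it is contractible.*

When $\pi$ is empty this follows from 2.1 and Smale's Theorem. Assume then that $\pi$ and $D^0$ are non-empty.

Let $B$ be the space of triples $\omega=(f,\mathbf c,y)$, where $(f,\mathbf c)\in\widetilde{\mathcal F}_m$, where $y$ is any configuration for $\pi$, and where the linear conditions defining $D$ hold with $y$ in place of $x$. The possible pairs $(\mathbf v,y)$ form a non-empty convex set. By 2.1 and Smale's Theorem, $B$ is contractible. We will show that $D$ is a retract of $B$.

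For $\omega\in B$ and a word $a$, there is a unique point $y'_a$ in the lap numbered $a_0$ with $f(y'_a)=y_{\tau a}$. These points are distinct, since their images are. By the definition of the ordering they form a configuration $y'$, which depends continuously on $\omega$. The triples with $y'=y$ correspond exactly to the points of $D$. Since $\tau$ has a cycle of length at least $3$, the map $f$ is not monotone on $I$.

Any two real maps taking $y$ to $y'$ are isotopic relative to the marked points $y_a$ and $\infty$. By Teichmüller's theorem [GL], this isotopy class contains a unique map $\phi$ of least dilatation $K(\omega)=(1+k)/(1-k)$. By uniqueness, $\phi$ is real and depends continuously on $\omega$. Its Beltrami coefficient is $k\bar Q/|Q|$, where $Q$ is a rational quadratic differential with $\iint|Q|=1$, whose poles are simple and lie at marked points. With $\phi'$ the lift of $\phi$, define a continuous map $T:B\to B$ by
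$$T\omega=(\phi\circ f\circ\phi'^{-1},\ \phi'(\mathbf c),\ y').$$
The pulled-back configuration of $T\omega$ is $\phi'(y')$. Hence $K(T\omega)\le K(\omega)$. Also $T\omega=\omega$ when $y'=y$.

**Lemma 4.2.** *As $\omega$ ranges over a compact subset of $B$, the configurations of all the iterates $T^n\omega$ stay in a compact set of configurations. Furthermore $D$ is compact.*

**Proof.** Choose $C\ge1$ bounding $|f'|$ and $|f''|$ on $I$ for all $f\in\mathcal P$. Then $|f(x)-f(z)|\le C|x-z|$, and
$$|f(x)-f(z)|\le C|x-z|^2\quad\text{if $f$ is not monotone on }[x,z].$$

Let $a,b$ be adjacent labels. We claim that $f$ fails to be monotone between $y'_{\tau^ia}$ and $y'_{\tau^ib}$ for some $i$. Otherwise the number of labels between $\tau^ia$ and $\tau^ib$ would be non-decreasing in $i$, hence eventually constant. From then on, adjacent labels in these intervals would remain adjacent, contrary to 3.2. We can take $i<N$, where $N$ is the number of pairs of labels. The same $i$ serves for all iterates of $\omega$, since $T$ changes $f$ only by increasing homeomorphisms of source and target.

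Let $\ell_n$ be the smallest gap in the configuration of $T^n\omega$. Following a shortest gap through one step, or through $N$ steps, we find
$$\ell_n\le C\,\ell_{n+1},\qquad \ell_n\le C^{2N}\ell_{n+N}^{\,2}.$$
Therefore $\ell_n\ge C^{-N}\min(\ell_0,C^{-2N})$ for all $n$.

At a point of $D$ the sequence $\ell_n$ is constant, so $\ell_0\ge C^{-2N}$. Thus the marked orbits cannot collide in a limit. It follows that $D$ is compact and that these orbits vary continuously on it. ∎

**Lemma 4.3.** *For each compact set of configurations there is a constant $\theta<1$ such that*
$$K(T\omega)-1\le\theta\,(K(\omega)-1)$$
*whenever $y$ and $y'$ lie in this set.*

**Proof.** We may assume that $K(T\omega)>1$. Let $Q_1$ be the differential belonging to $T\omega$. The lift $\phi'$ is isotopic to the extremal map for $T\omega$, and has coefficient $\nu=k\,\overline{f^*Q}/|f^*Q|$. The Reich–Strebel inequality [GL] states that
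$$K(T\omega)\le\iint|Q_1|\,\frac{\big|1+\nu\,Q_1/|Q_1|\big|^2}{1-|\nu|^2}.$$
The right side equals $(1+k^2+2k\gamma)/(1-k^2)$, where
$$\gamma=\operatorname{Re}\iint Q_1\,\frac{\overline{f^*Q}}{|f^*Q|}\le1 .$$
Consequently
$$K(\omega)-K(T\omega)\ \ge\ \tfrac12(1-\gamma)\,(K(\omega)-1).$$

Now let $y,y'$ range over the given compact set, let $f\in\mathcal P$ be subject only to $f(y'_a)=y_{\tau a}$, and let $Q,Q_1$ be arbitrary differentials of norm one for these two markings. These data form a compact set on which $\gamma$ is continuous. So it suffices to exclude $\gamma=1$, which would mean that $f^*Q$ is a multiple of $Q_1$.

In that case every non-critical preimage of a finite pole of $Q$ must be one of the $y'_a$. Now $Q$ has at least three finite poles. At most one label has two preimages under $\tau$, and the rest have at most one. Thus two of these poles have at most one non-critical preimage, and the third has at most two. Let $e\ge2$ be the degree of $f$. Counting with multiplicity, the number of critical points over these three poles is at least
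$$2\lceil(e-1)/2\rceil+\lceil(e-2)/2\rceil>e-1,$$
which is impossible. ∎

**Proof of 4.1.** By 4.2 and 4.3, the numbers $K(T^n\omega)-1$ tend to zero geometrically, uniformly on compact subsets of $B$. A real map of dilatation $K$ moves the points of $I$ by $O(K-1)$. Thus $f$, $\mathbf c$ and $y$ change by $O(K(T^n\omega)-1)$ at the $n$-th step, and $T^n\omega$ converges locally uniformly. By 4.2 the limit lies in $B$, and it satisfies $y'=y$. This defines a retraction of the contractible space $B$ onto $D$. ∎

## §5. Contractibility of Entropy Windows

Periodic orbits give lower bounds for entropy. To obtain upper bounds we must remove some of the sets $U_\alpha$. Let certain cycles of $\Pi$ be designated as *high*, and define closed sets
$$\Sigma=\widetilde{\mathcal F}_m\smallsetminus\bigcup_{\alpha\text{ high}}U_\alpha,\qquad E=\Sigma\cup\Lambda .$$
Define $\Sigma^0,E^0\subset P^m$ in the same way.

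**Lemma 5.1.** *Let $D^0$ be a model box not contained in $\Lambda^0$.*

*(a) The set $D^0\cap E^0$ is empty or contractible.*

*(b) Let $\mathcal B$ be a non-empty set of cycles $\alpha$ with $D^0\cap U^0_\alpha\ne\emptyset$, including every high cycle with this property. Then $D^0\cap E^0$ deformation retracts onto its intersection with $\bigcup_{\alpha\in\mathcal B}V^0_\alpha$.*

**Proof.** There is a point $\mathbf t\in[0,1)^m$ such that $D^0$ is cut out of $P^m$ by one condition on each coordinate, either $p_j=t_j$ or $p_j\ge t_j$.

(a) Move each $\mathbf p\in D^0$ straight towards $\mathbf t$, stopping at the last point of the segment which lies in $P^m$. The only inequalities which can stop the motion are those $p_j+p_{j+1}\ge1$ which fail at $\mathbf t$. These are crossed transversally, so the stopping point is continuous. The motion preserves $\Sigma^0$, since no coordinate increases. It also preserves $\Lambda^0$, since a point of a face $p_j+p_{j+1}=1$ either stays in that face or does not move.

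If $\mathbf t\in P^m$, the motion contracts $D^0\cap E^0$ to $\mathbf t$. Otherwise it deformation retracts both $D^0\cap E^0$ and the convex set $D^0$ onto the same subset of $\Lambda^0$.

(b) Let $\mathbf p^*\in D^0$ be the point whose free coordinates all equal $1$. It lies in $U^0_\alpha$ for every $\alpha\in\mathcal B$. Move $\mathbf p$ straight towards $\mathbf p^*$ until it first meets $\bigcup_{\mathcal B}V^0_\alpha$. The stopping point is continuous, since the inequalities defining these sets are strict at $\mathbf p^*$. Until it stops, the moving point avoids every high $U^0_\alpha$. So a point which moves at all stays in the closed set $\Sigma^0$. ∎

**Lemma 5.2.** *For every box $D$, the set $D\cap E$ is empty if $D^0\cap E^0$ is empty, and is contractible otherwise.*

**Proof.** We use induction on $\dim D^0$. Let $\mathcal B$ be the set of high cycles with $D^0\cap U_\alpha^0\ne\emptyset$. If $D^0\subset\Lambda^0$, or if $\mathcal B$ is empty, then $D^0\subset E^0$. By (2) we also have $D\subset E$, and 4.1 applies.

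Otherwise put
$$Z=\bigcup_{\alpha\in\mathcal B}D\cap V_\alpha,\qquad L=Z\cap E,$$
and let $L^0$ be the corresponding subset of $P^m$. By (2), $D=(D\cap E)\cup Z$.

A point of $D\cap V_\alpha\cap E$ either lies in $\Lambda$ or lies outside $U_\alpha$. Hence $L$ is the union of the sets $D'\cap E$, where the box $D'$ is obtained from some $D\cap V_\alpha$ by imposing one more equation: either $v_j=v_{j+1}$, or an equality in (1) for $\alpha$. No such equation holds throughout $D^0$. So the models of these boxes, and of their intersections, have smaller dimension.

The set $L^0$ has the corresponding cover. By induction and 5.1(a), the two covers have the same nerve and contractible non-empty intersections. Thus $L\simeq L^0$, and $L^0\simeq D^0\cap E^0$ by 5.1(b).

If $D^0\cap E^0$ is empty, then so is $L$. Since $D$ is connected and $Z$ is non-empty by 4.1, it follows that $D\cap E$ is empty. Otherwise $L$ is a contractible polyhedron, and so is a retract of $Z$. Extending this retraction by the identity, we see that $D\cap E$ is a retract of the contractible set $D$. ∎

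**Main Theorem 5.3.** *Every window in $\mathcal F_m$ is contractible. In particular, every window in $\mathcal F$ is contractible.*

**Proof.** For $m\le0$ the entropy vanishes and $\mathcal F_m$ is contractible. Let $m\ge1$, and assume the result for $m-2$. We may work with the window $W=h^{-1}(J)$ in $\widetilde{\mathcal F}_m$. Since $W$ is open in a polyhedron, it suffices to show that each non-empty compact $Y\subset W$ is null-homotopic in $W$.

We construct a pattern $\Pi$ by two applications of 3.1.

- If $0\notin J$, choose $t_1\in J$ below $h(Y)$. Cover $Y$ by sets $U_\alpha$ with $h>t_1$ on $V_\alpha$.
- If $\log(m+1)\notin J$, choose $t_2<t_3$ in $J$ above $h(Y)$. Cover $\{h\ge t_3\}$ by sets $U_\alpha$, of much larger periods, with $h>t_2$ on $V_\alpha$. These are the high cycles.

Let $Z=\widetilde{\mathcal F}_m$ if $0\in J$. Otherwise let $Z$ be the union of the $V_\alpha$ over all cycles of $\Pi$, including the high ones. In either case
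$$Y\subset Z\cap\Sigma\subset W .$$

The set $Z\cap E$ is contractible. When $0\in J$ this is 5.2, since $E^0\supset\Lambda^0\neq\emptyset$. When $0\notin J$, Lemma 5.2 and the Nerve Theorem give
$$Z\cap E\simeq E^0\cap\bigcup V^0_\alpha ,$$
and the right side is contractible by 5.1 with $D^0=P^m$.

It remains to extend the inclusion $Z\cap\Sigma\to W$ over $Z\cap E=(Z\cap\Sigma)\cup(Z\cap\Lambda)$. If $\Lambda\cap W$ is empty, then $J$ lies above $h(\Lambda)$. In that case $h>t_1$ on $Z$, so $Z\cap\Lambda$ is empty and there is nothing to do. Otherwise $\Lambda\cap W$ is homotopy equivalent to a window in $\mathcal F_{m-2}$, by 2.1, and so is contractible. The inclusion of $Z\cap\Sigma\cap\Lambda$ then extends to a map $Z\cap\Lambda\to\Lambda\cap W$.

Thus the inclusion $Y\to W$ factors through the contractible set $Z\cap E$. ∎

## §6. Cellularity of Isentropes

We use the following theorem of McMillan [Mc], extended to $n=4$ by Freedman [F] and Repovš [Re].

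**Cellularity Criterion.** *Let $X\subset\mathbb R^n$, $n\ge3$, be a compact set with arbitrarily small contractible open neighborhoods. Suppose that each neighborhood $N$ contains a neighborhood $N'$ such that every loop in $N'\smallsetminus X$ is null-homotopic in $N\smallsetminus X$. Then $X$ is cellular.*

**Theorem 6.1.** *Every isentrope $X=\{h=h_0\}$ in $\mathcal F$ is a cellular subset of $\mathbb R^{n}$, where $n=d-1$.*

**Proof.** Take an interior point of the convex body $\mathcal F$ as origin. Extend $h$ to $\mathbb R^n$ by making it constant along rays outside $\mathcal F$. Let $G_\epsilon$ be the interior of $(1+\epsilon)\mathcal F$. The sets
$$N_\epsilon=\{x\in G_\epsilon\;;\;|h(x)-h_0|<\epsilon\}$$
form a neighborhood basis for $X$. Each deformation retracts onto a window, and so is contractible. Hence $X$ has the Čech cohomology of a point. For $n=2$ this says that $X$ is a continuum which does not separate the plane, and such a set is cellular.

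Let $n\ge3$. The set $G_\epsilon\smallsetminus X$ is covered by the simply connected shell $G_\epsilon\smallsetminus\mathcal F$ and by the two disjoint open sets
$$O^+=G_\epsilon\cap\{h>h_0\},\qquad O^-=G_\epsilon\cap\{h<h_0\}.$$
Each of these two is contractible or empty by 5.3. By van Kampen's theorem, the fundamental group of $G_\epsilon\smallsetminus X$ is free. By Alexander duality this space is connected and has $H_1=0$. So it is simply connected.

When $O^\pm$ is non-empty, $O^\pm\cap N_\epsilon$ is a contractible open set by 5.3, hence an absolute retract. Therefore the identity map on the part of $O^\pm$ where $|h-h_0|\le\epsilon/2$ extends to a map $O^\pm\to O^\pm\cap N_\epsilon$. Together with the identity where $h=h_0$, these give a continuous map
$$G_\epsilon\smallsetminus X\to N_\epsilon\smallsetminus X$$
which fixes $N_{\epsilon/2}\smallsetminus X$. Every loop in $N_{\epsilon/2}\smallsetminus X$ is therefore null-homotopic in $N_\epsilon\smallsetminus X$. ∎

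## §7. Cubic Isentropes Which Are Not Path Connected

Let $d=3$ and $2<s<1+\sqrt2$. Let $X$ be the isentrope $h=\log s$ in the family $\mathcal R$, of shape $(\sigma_0\sigma_1\sigma_2)=(-+-)$ or $(+-+)$. We compare the maps in $X$ with the maps of constant slope
$$q_e(u)=\sigma_1s\min(|u|,\,4-u)+e,$$
whose turning points are $0$ and $2$. Put $e_0=0$ for the shape $(-+-)$, and $e_0=4s/(s+1)$ for the shape $(+-+)$. Then $0$ is periodic under $q_{e_0}$, with period $p=1$ or $p=2$ respectively.

**Lemma 7.1.** *For each $f\in X$ there are a unique number $e(f)$ and a unique continuous non-decreasing $H_f:I\to\mathbb R$ with*
$$H_f\circ f=q_{e(f)}\circ H_f,\qquad H_f(c_1)=0,\qquad H_f(c_2)=2 .$$
*Both $e(f)$ and $H_f(x)$ depend continuously on $(f,x)$. The function $e$ takes values on both sides of $e_0$.*

**Proof.** By [MTh], $f$ is monotonely semiconjugate to a map of slope $\pm s$. Since $s>2$, no lap is collapsed, and an affine change of coordinate gives the stated form.

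Choose a sequence of closed laps containing the successive images of $x$. Iterating the inverse branches of $q_e$ gives $H_f(x)=A+Be$. Here $A$ and $B=\sum_{i\ge1}\pm s^{-i}$ depend only on the sequence, and do so continuously. Since $s>2$, we have $B\ne0$. Taking $x=c_1$ determines $e$, and then $H_f$ is determined. A limit of such lap sequences is a lap sequence for the limit of $(f,x)$, and continuity follows.

The endpoints $\beta_\pm(e)$ of $H_f(I)$ are the two fixed points, or the orbit of period two, of the outer branches of $q_e$. They are affine functions of $e$ with slope of modulus less than $1$, while the turning values have slope $1$. For both shapes,
$$\beta_-(e_0)=-\frac{4s}{s^2-1},\qquad\beta_+(e_0)=\frac{4s^2}{s^2-1}.$$
The turning values of $q_{e_0}$ lie strictly between these, because $s<1+\sqrt2$. So the local maximum can equal $\beta_+(e)$ only for $e>e_0$, and the local minimum can equal $\beta_-(e)$ only for $e<e_0$. Both cases occur in $X$, since the entropy runs from $0$ to $\log3$ along each of the edges $p_1=1$ and $p_2=1$ of $P^2$. ∎

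Put $\lambda=s^p$ and $\delta=\sigma_1(e-e_0)/(s-1)$. For the shape $(+-+)$, reverse the orientations of both $I$ and the $u$-line in the next formula and in the proof of 7.2, keeping the names of the turning points. Then in both cases, for $u$ and $\delta$ near zero,
$$q_e^{\circ p}(u)=\lambda|u|+(\lambda-1)\delta. \tag{3}$$

**Lemma 7.2.** *Suppose that there are $n\ge1$ and $\rho>1$ such that the $n$-th image under $q_e$ of the second turning point has modulus $(\rho-1)|\delta|$ for all small $\delta$. If $\log\rho/\log s$ is irrational, then $X$ is not path connected.*

**Proof.** Otherwise, by 7.1, there is a path $f_t$ in $X$ with $\delta=0$ at $t=0$ and $\delta>0$ for $t>0$. Write $F_t=f_t^{\circ p}$ and $H_t=H_{f_t}$. Let $W$ be the preimage under $H_0$ of a small closed interval around $0$. After shortening the path, we may assume that (3) applies on $H_t(W)$, and that $c_1$ is the only critical point of $F_t$ in $W$. It is a local minimum.

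*Step 1. The limit map has a saddle-node.* For $t>0$, formula (3) shows that $F_t(x)>x$ on $W$. Hence $F_0(x)\ge x$ on $W$. Since $F_0$ maps $H_0^{-1}(0)$ into itself, the right endpoint $\beta$ of this interval is fixed, and $F_0'(\beta)=1$.

There is no other fixed point in $W$. Any other would also have multiplier $1$, and between the two $F_0'$ would have a positive local minimum. This is impossible because $F_0$ has negative Schwarzian derivative. So the points $x_k(t)=F_t^{\circ k}(c_1)$ increase to $\beta$ when $t=0$, and increase past $\beta$ when $t>0$.

*Step 2. The two critical orbits keep their relative position.* Write $\rho=\lambda^{j+\theta}$, with $j\geq0$ an integer and $\theta\in(0,1)$ irrational. For $k>j$ put $y_k(t)=F_t^{\circ(k-j)}(f_t^{\circ n}(c_2))$. As long as these orbits remain in $W$, (3) gives
$$H_t(x_k)+\delta=\lambda^k\delta,\qquad H_t(y_k)+\delta=\lambda^{k+\theta}\delta. \tag{4}$$
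Thus $x_k\le y_k\le x_{k+1}$ for $t>0$, and by continuity also for $t=0$. Put
$$r_k(t)=\frac{y_k-x_k}{x_{k+1}-x_k}\in[0,1].$$

The intervals $[x_k,x_{k+1}]$ do not overlap, and $F_t''/F_t'$ is uniformly bounded near $\beta$. So $r_k(t)$ changes only by a factor $1+O(\eta)$ while these intervals cross the $\eta$-neighborhood of $\beta$. It follows that $r_k(0)$ tends to a limit $r$. Furthermore, for $t$ sufficiently small in terms of $\eta$,
$$r_k(t)=r+O(\eta)\quad\text{whenever }[x_k(t),x_{k+1}(t)]\subset(\beta-\eta,\beta+\eta). \tag{5}$$

*Step 3. A symmetry of $H_0$.* Let $G$ be the inverse of $F_0$ just to the right of $\beta$, and fix a base point $x_*$ there. By the same distortion estimate,
$$\Phi(x)=\lim_{l\to\infty}\frac{G^{\circ l}(x)-G^{\circ l}(x_*)}{G^{\circ (l-1)}(x_*)-G^{\circ l}(x_*)}$$
exists and is an increasing homeomorphism onto a left half-line. Since $F_0'(\beta)=1$, it satisfies $\Phi\circ F_0=\Phi+1$. This is the outgoing Fatou coordinate.

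Let $x>\beta$ be close to $\beta$. For any small $t_*>0$ the orbit $x_k(t_*)$ passes $x$, while the orbit $x_k(0)$ never does. By the intermediate value theorem there are $t_i\to0$ and $k_i\to\infty$ with $x_{k_i}(t_i)=x$, the orbit up to that time lying in $W$. Pass to a subsequence along which $y_{k_i}(t_i)$ tends to a limit $y$. By (4),
$$H_0(y)=\lambda^\theta H_0(x).$$
For fixed $l$, the points with index $k_i-l$ tend to $G^{\circ l}(x)$ and $G^{\circ l}(y)$. Applying (5) and letting $l\to\infty$, we obtain $\Phi(y)=\Phi(x)+r$.

Thus the continuous function $\Psi=\log_\lambda H_0\circ\Phi^{-1}$ satisfies
$$\Psi(\xi+1)=\Psi(\xi)+1,\qquad\Psi(\xi+r)=\Psi(\xi)+\theta$$
on a left half-line. The first equation makes $\Psi(\xi)-\xi$ periodic, hence bounded, and the second then forces $r=\theta$. So $\Psi(\xi)-\xi$ has both $1$ and the irrational number $\theta$ as periods, and is constant. Therefore $H_0$ is strictly increasing on some interval $V$ to the right of $\beta$.

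*Step 4. The contradiction.* Both critical points of $f_0$ eventually map into $[x_1(0),\beta)$, which lies in the interior of $H_0^{-1}(0)$. Since $q_{e_0}$ is finite-to-one, $H_0$ is constant near each critical point. For the same reason $H_0$ is strictly increasing on every image $f_0^{\circ k}(V)$. These images therefore contain no critical point. But then the length of $H_0(f_0^{\circ k}(V))$ grows like $s^k$, which is impossible. ∎

**Proof of Theorem B.** For each shape and each $N\ge3$ we exhibit a slope $s\in(2,1+\sqrt2)$ satisfying the hypothesis of 7.2. In both cases the defining equation has a root in this interval by the intermediate value theorem, and different values of $N$ give different slopes. We use the original coordinate $u$.

*The shape $(-+-)$.* Let
$$s^N(s-2)=2(s-1).$$
(For $N=3$ this gives $s=2.2227\ldots$) The orbit of $u_0=2$ under $q_0$ is
$$2\mapsto2s\mapsto-2s(s-2)\mapsto2s^2(s-2)\mapsto\cdots\mapsto2s^{N-1}(s-2)=\frac{4(s-1)}s\mapsto4\mapsto0 .$$
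Here $u_3,\dots,u_{N-1}$ lie in the increasing lap, while $u_1,u_2,u_N,u_{N+1}$ lie in decreasing laps, and $u_{N+2}=0$.

For small $\delta$, write $q_e^{\circ i}(2)=u_i+(\zeta_i-1)\delta$. Then $\zeta_1=s$, and each step replaces $\zeta$ by $s\zeta$ or by $s(2-\zeta)$, according as the lap is increasing or decreasing. Using the equation for $s$, we find
$$\zeta_N=\frac{2(s-1)}s+2s^{N-2},\qquad\zeta_{N+1}=2-2s^{N-1},\qquad\zeta_{N+2}=2s^N .$$
Thus $\rho=2s^N$. If $\log\rho/\log s$ were rational, some power of $s$ would be a power of $2$, and every conjugate of $s$ would have modulus $s>2$. This is impossible, since $s$ is a root of the monic polynomial $x^{N+1}-2x^N-2x+2$, so that the product of its conjugates divides $2$.

*The shape $(+-+)$.* Let
$$s^N(1+2s-s^2)=2(2s-1),$$
and put $\gamma=4s/(s^2-1)$. The left branch of $q=q_{e_0}$ multiplies $u+\gamma$ by $s$, and $q(2)+\gamma=\gamma(1+2s-s^2)/2$. It follows that $q^{\circ i}(2)<0$ for $1\le i<N$, that $q^{\circ N}(2)=4/(s+1)$ lies in the middle lap, and that $q^{\circ(N+1)}(2)=0$. The derivative of $q_e^{\circ(N+1)}(2)$ with respect to $e$ is $1-s(1+s+\dots+s^{N-1})$. Hence
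$$\rho=s^{N+1}-2s+2 .$$

Now $s$ is a root of $x^{N+2}-2x^{N+1}-x^N+4x-2$. By its $2$-adic Newton polygon, this polynomial has $N$ roots of valuation $1/N$, and one of its two remaining roots is $1$. The algebraic integer $s$ is irrational, so it has at least two conjugates, and one of them must have valuation $1/N$. The corresponding conjugate of $\rho$ has valuation $1$. So a rational value of $\log\rho/\log s$ could only be $N$. But $\rho-s^N=(s-1)(s^N-2)>0$.

Finally, a contractible space is path connected, and so is a locally connected continuum. ∎

## Appendix: Polynomials of Degree Exactly $d$

Let $\mathcal F$ be $\mathcal P^+$ or $\mathcal P^-$, and let $\mathcal F'\subset\mathcal F$ be the convex subset of maps of degree exactly $d$. We show that any two maps $f_0,f_1\in\mathcal F'$ with the same entropy $h_0$ lie in a connected subset of the isentrope in $\mathcal F'$.

By 5.3, for each $\epsilon>0$ they can be joined by a path on which $|h-h_0|<\epsilon$. Pushing this path into the interior of $\mathcal F$, we may assume that it lies in $\mathcal F'$. The problem is to keep the leading coefficient away from zero as $\epsilon\to0$. We use the stretching deformation of Branner and Hubbard [BH].

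Let $G_f$ be the Green function of the filled Julia set, and let $M(f)$ be its largest value at a critical point. The function $M$ is continuous and invariant under affine conjugacy, and it is proper on the space of monic centered polynomials of degree $d$ [BH].

For $0<\kappa\le1$, let $S_\kappa(f)$ be the set of all conjugates $\phi\circ f\circ\phi^{-1}$, where $\phi$ is real with dilatation at most $1/\kappa$, and where the Beltrami coefficient of $\phi$ is $f$-invariant and equals
$$\frac{\kappa-1}{\kappa+1}\,\frac{\bar\partial G_f}{\partial G_f}$$
on the basin of infinity. These conjugates lie in $\mathcal F'$, have the same entropy as $f$, and satisfy $M=\kappa M(f)$. The coefficients in question form a non-empty convex set, so $S_\kappa(f)$ is connected. By the compactness of quasiconformal maps and the continuity of $G_f$, the set $S_\kappa(f)$ is compact and depends upper semi-continuously on $(\kappa,f)$. Also $S_1(f)=\{f\}$.

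Choose $R$ larger than $M(f_0)$ and $M(f_1)$. Replace each point $f$ of our path by $S_\kappa(f)$, with $\kappa=R/\max(R,M(f))$. We obtain a continuum containing $f_0$ and $f_1$, on which $M\le R$ and $|h-h_0|<\epsilon$. As $\epsilon\to0$, a subsequence of these continua converges to a continuum $\Gamma\subset\mathcal F$ on which $h=h_0$.

Suppose that $g\in\Gamma$ has degree less than $d$. Then $g=\lim g_n$ with $g_n\in\mathcal F'$ and $M(g_n)\le R$. Write $g_n=L_n^{-1}\circ\tilde g_n\circ L_n$, with $\tilde g_n$ monic and centered and $L_n$ affine. The $\tilde g_n$ are bounded. So are the sets $L_n(I)$, which lie in their filled Julia sets. The derivative $L_n'$ tends to zero along with the leading coefficient of $g_n$. Hence
$$g_n''=L_n'\cdot(\tilde g_n''\circ L_n)\to0\quad\text{on }I,$$
and $g$ is the unique map of degree at most one with the given boundary values.

If $\Gamma$ does not contain this map, then $\Gamma\subset\mathcal F'$ and we are done. If it does, then $h_0=0$. The map $g$ has an open convex neighborhood $N$ in $\mathcal F$ consisting of monotone maps or of contractions, so that $h=0$ on $N$. Take a smaller open neighborhood $N'$ of $g$ with closure in $N$. Every component of $\Gamma\smallsetminus N'$ meets the boundary of $N'$, and hence meets the convex set $N\cap\mathcal F'$. Therefore $(\Gamma\cup N)\cap\mathcal F'$ is a connected subset of the zero isentrope which contains $f_0$ and $f_1$. This completes the proof of Theorem A. ∎
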